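\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\np}{\nabla^{\perp}}

\title{Berezinskii--Kosterlitz--Thouless Phase of the\\ 2D Random-Phase XY Model on the Nishimori Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional XY and Villain models with quenched random phases on the Nishimori line. We prove that at low temperature the averaged two-point function decays as a power of the distance, with exponent $1/(\pi\beta)$ to leading order. These frustrated models therefore have a Berezinskii--Kosterlitz--Thouless phase. The proof treats the two-point observable as a scale-by-scale perturbation of a finite-range renormalisation group flow, which acts on the disorder and pairs its vortices. The lower bound holds for every even edge weight of small variance.
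\end{abstract}

\section{Introduction}

The random-phase XY model is a system of planar spins in which every edge favours a quenched random angle between its endpoints. Let $\T=\R/2\pi\Z$, let $\Lambda\subset\Z^2$ be finite with edge set $E(\Lambda)$, and let $p$ be an even, continuous, strictly positive probability density on $\T$. Given phases $\omega\in\T^{E(\Lambda)}$, the Gibbs expectation on $\T^\Lambda$ is
\begin{equation}\label{eq:model}
\langle O\rangle_{\omega,\Lambda}=\frac1{Z(\omega)}\int O(\theta)\prod_{e\in E(\Lambda)}p(\omega_e-\nabla\theta_e)\,d\theta ,
\end{equation}
where $d\theta$ is normalised Haar measure and $\nabla\theta_e$ is the increment of $\theta$ along $e$. The XY and Villain models at inverse temperature $\beta$ are given by
\[
p(t)\propto e^{\beta\cos t}\qquad\text{and}\qquad p(t)\propto\sum_{k\in\Z}e^{-\frac\beta2(t+2\pi k)^2}.
\]
The model is on the \emph{Nishimori line} \cite{Nis,ON} when the $\omega_e$ are independent with the same density $p$. We assume this throughout, and write $\P,\E$ for the law of $\omega$ and its expectation.

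Without disorder, Fr\"ohlich and Spencer \cite{FS} proved that correlations decay only polynomially at low temperature. This is the Berezinskii--Kosterlitz--Thouless (BKT) phase. New proofs were given in \cite{AHPS,EL}, and recent work on the pure models includes \cite{OAI,PW}. The phase also survives random dilution of the lattice \cite{DEG,DG}, which keeps the interaction ferromagnetic. Random phases introduce frustration. The dual height function then has complex weights, and Ginibre's inequalities are no longer available.

Rubinstein, Shraiman and Nelson \cite{RSN} predicted that a BKT phase exists for weak random phases. The prediction was questioned in \cite{Kor} and revised in \cite{NSKL}; see \cite{ON} for the role of the Nishimori line and \cite{APV} for simulations. The closest rigorous work is that of Garban and Spencer \cite{GSp}, who built on \cite{AMMSS} to prove long-range order on the Nishimori line in dimensions $d\ge3$. Their argument averages over random paths whose number of intersections has exponential tails, and it does not apply in the plane. To our knowledge, no polynomial lower bound has been proved for $d=2$.

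In this paper we prove such a bound and find the exponent to leading order. In one step we split the observable over scales, as Park \cite{Park} does when inserting point observables into a renormalisation group flow.

\subsection{Results}

\subsubsection{Two-point function.}
For $x\in\Z^2\setminus\{0\}$, with Euclidean norm $|x|$, let
\[
O_x=e^{i(\theta_x-\theta_0)},\qquad \Lambda_x=[-6|x|,6|x|]^2\cap\Z^2 .
\]

\begin{theorem}\label{thm:main}
There are $\beta_0,c,C>0$ such that, for the XY and Villain models with $\beta\ge\beta_0$, every $x\ne0$ and every finite $\Lambda\supset\Lambda_x$,
\begin{equation}\label{eq:main}
c\,|x|^{-\frac{1+s(\beta)}{\pi\beta}}\ \le\ \E\langle\cos(\theta_x-\theta_0)\rangle_{\omega,\Lambda}\ =\ \E\big|\langle O_x\rangle_{\omega,\Lambda}\big|^2\ \le\ C\,|x|^{-\frac1{\pi\beta}} .
\end{equation}
Here $s(\beta)=O(\beta^{-1})$ for the XY model and $s(\beta)=O(e^{-c\beta})$ for the Villain model.
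\end{theorem}

The new part is the lower bound. The equality is Nishimori's identity, and the upper bound follows from the method of McBryan and Spencer \cite{MS}. The exponent is twice the spin-wave exponent of the pure model, because the disorder contributes as much as the thermal fluctuations.

\subsubsection{Implications.}
Let $\chi_N(\beta)=\sum_{x\in\Lambda}\E\langle\cos(\theta_x-\theta_0)\rangle_{\omega,\Lambda}$ for $\Lambda=[-N,N]^2\cap\Z^2$.

\begin{corollary}[BKT transition]\label{cor:bkt}
For both models and small $\beta$, the two-point function decays exponentially and $\sup_N\chi_N(\beta)<\infty$. For large $\beta$ there is no long-range order, but $\chi_N(\beta)\ge cN^{2-O(1/\beta)}$.
\end{corollary}

The model is also the posterior distribution of a statistical problem. Let $\theta^*$ be uniform on $\T^{\Z^2}$ and independent of $\omega$, and suppose that only $Y=\nabla\theta^*+\omega$ is observed. It was shown in \cite{AMMSS} that $\theta_x^*-\theta_0^*$ cannot be recovered as $|x|\to\infty$. We obtain the rate at which the information is lost.

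\begin{corollary}[Synchronisation]\label{cor:sync}
Under the assumptions of Theorem~\ref{thm:main},
\[
c\,|x|^{-\frac{1+s(\beta)}{2\pi\beta}}\le\sup_{|T|\le1}\big|\E\big[T(Y)\,e^{-i(\theta^*_x-\theta^*_0)}\big]\big|\le C\,|x|^{-\frac1{2\pi\beta}},
\]
where the supremum is over measurable functions of $(Y_e)_{e\in E(\Lambda)}$.
\end{corollary}

\subsubsection{General weights.}
The lower bound needs no convexity or positive definiteness of the interaction. From now on we represent $\omega_e$ by a real number in $(-\pi,\pi]$.

\begin{theorem}\label{thm:general}
There are absolute constants $v_0,\delta_0,c>0$ with the following property. Suppose that
\begin{equation}\label{eq:ass}
v:=\E\,\omega_e^2\le v_0,\qquad \P(|\omega_e|\ge\pi/4)\le\delta\quad\text{for some }\delta\in(0,\delta_0].
\end{equation}
Then for every $x\neq0$ and every finite $\Lambda\supset\Lambda_x$,
\[
\E\big|\langle O_x\rangle_{\omega,\Lambda}\big|\ge c\,|x|^{-\frac v{2\pi}-\delta^{1/103}} .
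\]
\end{theorem}

By Chebyshev's inequality one may take $\delta=2v$. So every weight of sufficiently small variance gives a BKT lower bound. We have not tried to optimise the numerical exponents.

\subsection{Remarks and conjectures}

\subsubsection{Other graphs and random couplings.}
Theorem~\ref{thm:general} follows from a gauge identity, valid on every finite graph with edge-dependent weights, and an estimate that involves only the edges of $\Lambda_x$. It therefore holds on a torus, and after adding further edges with their own Nishimori phases. It also holds when the weights $p_e$ are i.i.d.\ and $\omega_e$ is drawn from $p_e$. In that case the identity is applied conditionally on the weights, and \eqref{eq:ass} is needed only for the averaged density.

\subsubsection{Relation to the pure XY model.}
The inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} states that, for the XY weight, $\langle\cos(\theta_x-\theta_0)\rangle_{\omega,\Lambda}$ is largest at $\omega=0$. Hence $|\langle O_x\rangle_{\omega,\Lambda}|\le\langle O_x\rangle_{0,\Lambda}$ by a gauge transformation. Theorem~\ref{thm:general} thus also gives a short proof of the Fr\"ohlich--Spencer lower bound, with exponent $(1+O(\beta^{-1}))/(2\pi\beta)$.

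\subsubsection{Conjecture away from the Nishimori line.}
The BKT phase is expected to occupy an open region of the temperature--disorder plane that extends to zero temperature \cite{NSKL}. Our argument uses the gauge identity in an essential way and does not address points off the line. We also expect \eqref{eq:main} to hold with a single exponent on both sides, which we do not prove.

\subsection{Renormalisation group method}

By the gauge identity, $\E|\langle O_x\rangle_{\omega,\Lambda}|\ge|\E T|$ for every function $T(\omega)$ of modulus one that transforms like $O_x$ under gauge transformations. If $\gamma$ is a path from $0$ to $x$, then $e^{i(\omega,\gamma)}$ transforms correctly, but its mean is exponentially small. If $j$ is a well spread unit flow from $0$ to $x$, then $e^{i(\omega,j)}$ has mean about $|x|^{-v/2\pi}$, but it does not transform correctly. The ratio of the two is a function of the real numbers $\curl\omega$, and these are gauge invariant only modulo $2\pi$. The problem is to guess the missing integers, which are the vortices of the disorder.

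\subsubsection{Bulk RG.}
We improve the guess along a sequence of scales. At each scale, the charge of an isolated error is measured with a logarithmic test function and cancelled by a charge placed nearby. This turns the error into a dipole. The uncancelled errors are irrelevant, and the dipoles add a summable correction to the variance of the disorder.

The grouping of charges into neutral clusters goes back to \cite{FS}. Correcting sparse errors scale by scale is familiar from \cite{Gacs,BH}, and a multi-scale estimator for a finite group appears in \cite{AMMSS}. A related problem, the recovery of a free field from its values modulo a period, is studied in \cite{GSe}.

\subsubsection{Observable RG.}
In \cite{Park}, a two-point observable of the Discrete Gaussian model is rewritten as a shift of the environment. The shift is split into pieces, one for each scale, each living on boundedly many blocks near the two insertion points. These pieces perturb the bulk flow of \cite{BPR} and contribute a controlled amount of free energy per scale.

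We likewise split $j$ over scales. At distance $r$ from the insertion points we stop the bulk flow at a scale below $r$. The observable then becomes a product of $O(\log|x|)$ factors with finite-range dependence, each of them close to its spin-wave value. Our bulk flow is different from that of \cite{BPR,Park}, and no estimate from those papers is used.

\subsection{Notations}\label{sec:not}

Edges are oriented in the positive coordinate directions. We identify edges and plaquettes with their centres. The set $B(z,r)$ consists of the edges, or the plaquettes, within $|\cdot|_\infty$-distance $r$ of $z$. Distances and diameters refer to $|\cdot|_\infty$ unless we write $|\cdot|$. We set
\[
d(z)=\min\{|z|_\infty,|z-x|_\infty\}.
\]
Let $e^+$ and $e^-$ be the plaquettes to the left and right of an edge $e$. For $f$ on plaquettes and $g$ on edges, define
\[
\np f(e)=f(e^+)-f(e^-),\qquad (\curl g,f)=(g,\np f),
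\]
where $(\cdot,\cdot)$ is the $\ell^2$ inner product. Thus $\curl g$ is the circulation around a plaquette, and $\curl\nabla=0$.

We extend $\omega$ to an i.i.d.\ field on all edges of $\Z^2$. A random field $X$ is \emph{$r$-local} if $X(z)$ is a function of $(\omega_e)_{e\in B(z,r)}$. It is \emph{odd} if it changes sign under $\omega\mapsto-\omega$, almost surely. The letters $c,C$ denote positive absolute constants that may change between occurrences.

\section{Two-point function as a shift of the environment}

\subsection{Gauge identity}

A function $T$ on $\T^{E(\Lambda)}$ is \emph{covariant} if $T(\omega+\nabla\theta)=O_x(\theta)T(\omega)$ for all $\omega$ and $\theta$. The following identity is standard \cite{Nis,ON,GSp}.

\begin{lemma}\label{lem:gauge}
If $T$ is bounded, measurable and covariant, then $\E\big[T\,\overline{\langle O_x\rangle}_{\omega,\Lambda}\big]=\E T$. In particular, $\E\langle O_x\rangle_{\omega,\Lambda}=\E|\langle O_x\rangle_{\omega,\Lambda}|^2$, and $\E|\langle O_x\rangle_{\omega,\Lambda}|\ge|\E T|$ whenever $|T|\le1$.
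\end{lemma}

\begin{proof}
Write $\mathsf p(\omega)=\prod_ep(\omega_e)$. The partition function $Z(\omega)=\int\mathsf p(\omega+\nabla\theta)\,d\theta$ is invariant under $\omega\mapsto\omega+\nabla\theta$. Substituting $\omega=\omega'+\nabla\theta$ gives
\[
\iint\frac{\mathsf p(\omega)\,\mathsf p(\omega-\nabla\theta)}{Z(\omega)}\,T(\omega)\overline{O_x(\theta)}\,d\theta\,d\omega
=\iint\frac{\mathsf p(\omega'+\nabla\theta)\,\mathsf p(\omega')}{Z(\omega')}\,T(\omega')\,d\theta\,d\omega'=\E T .
\]
The function $\omega\mapsto\langle O_x\rangle_{\omega,\Lambda}$ is itself covariant, which gives the second assertion. The last one is immediate.
\end{proof}

\subsection{Spreading the observable}

\begin{lemma}\label{lem:flow}
There are an integer-valued function $\gamma$ on edges and a real function $h$ on plaquettes, both vanishing at points $z$ with $|z|>3|x|$, such that $(\nabla\theta,\gamma)=\theta_x-\theta_0$ for all $\theta$, and $j=\gamma+\np h$ satisfies
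\begin{equation}\label{eq:flow}
|j(e)|\le\frac C{d(e)},\qquad \|j\|_2^2\le\frac1\pi\log|x|+C .
\end{equation}
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$. For $y\in\Z^2$, let $2\pi j^y(e)$ be the signed angle subtended at $y$ by the segment from $e^-$ to $e^+$. By counting winding numbers, $j^y$ has outgoing flux $1$ at $y$ and $0$ at every other vertex. If $e$ points in direction $\mu$, then
\[
j^0(e)=\frac{e_\mu}{2\pi|e|^2}+O(|e|^{-2}).
\]
Let $a(z)=\frac1{2\pi}\operatorname{Arg}\frac z{z-x}\in(-\frac12,\frac12]$ and $\gamma=j^0-j^x-\np a$. Then $\gamma$ is integer-valued, and it vanishes unless the segment $[e^-,e^+]$ meets $[0,x]$. Since $\np a$ has no divergence, $\gamma$ is a unit flow from $0$ to $x$. Hence $(\nabla\theta,\gamma)=\theta_x-\theta_0$.

Put $h=\psi a$, where $\psi(z)=\min\{1,(3-|z|/|x|)_+\}$. If $\psi(e^\pm)=1$, then $j(e)=j^0(e)-j^x(e)$. On the remaining edges $\gamma=0$ and $|j|\le C/|x|$, and $j$ vanishes for $|e|>3|x|+1$. This gives the first bound in \eqref{eq:flow}. For the second, sum over $|e|\le2|x|$. Each of $(j^0)^2$ and $(j^x)^2$ contributes $\frac1{2\pi}\log|x|+O(1)$, and $|j^0j^x|$ contributes $O(1)$. The other edges contribute $O(1)$.
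\end{proof}

\subsection{Upper bounds}

Both bounds of the next lemma are classical. We include the proofs to show that they are uniform in the phases.

\begin{lemma}\label{lem:upper}
Consider the XY or Villain weight, any $\omega$, and any finite $\Lambda\ni0,x$. If $\beta\ge1$, then $|\langle O_x\rangle_{\omega,\Lambda}|\le C|x|^{-1/(2\pi\beta)}$. If $\beta$ is small enough, then $|\langle O_x\rangle_{\omega,\Lambda}|\le Ce^{-c|x|}$.
\end{lemma}

\begin{proof}
Both weights are entire and satisfy $|p(t+iu)|\le p(t)e^{\beta(\cosh u-1)}$ for real $t,u$. As in \cite{MS}, the complex shift $\theta\mapsto\theta+iu$ gives
\[
|\langle O_x\rangle_{\omega,\Lambda}|\le\exp\Big(-(u_x-u_0)+\beta\sum_e(\cosh\nabla u_e-1)\Big).
\]
Take $u_y=b\log\frac{|y|\vee1}{|y-x|\vee1}$ with $b=1/(2\pi\beta)$. Then $u_x-u_0=2b\log|x|$ and $|\nabla u_e|\le Cb/d(e)$. For $|e|\ge2|x|$ we also have $|\nabla u_e|\le Cb|x|/|e|^2$. Summing as in Lemma~\ref{lem:flow} gives $\|\nabla u\|_2^2\le b^2(4\pi\log|x|+C)$ and $\sum_e(\nabla u_e)^4\le Cb^4$. The exponent is therefore at most $-b\log|x|+C$.

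For small $\beta$, expand every weight as $p=\min p+(p-\min p)$, and call an edge open if it carries the second term. Given $\theta$, the edges are open independently, each with probability at most $r=1-\min p/\max p$. Given the open edges, $O_x$ has mean zero unless they connect $0$ to $x$, because the spins in the cluster of $0$ can be rotated together. Since $r\to0$ as $\beta\to0$, counting paths gives exponential decay.
\end{proof}

\subsection{Choice of parameters}

Under \eqref{eq:ass}, we set
\begin{equation}\label{eq:param}
L_0=\delta^{-1/103},\qquad L_{n+1}=L_n^{3/2},\qquad A_n=L_n^{1/100},\qquad Q_n=L_n^{1/80}.
\end{equation}
The scales need not be integers. The constants $v_0$ and $\delta_0$ are chosen small enough for the inequalities below. In particular $L_0$ exceeds any given absolute constant, and we use this without further comment to absorb constants into powers of $L_n$.

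\section{Overview of the proof}

The main theorems rest on the following estimate, which is proved in Section~\ref{sec:obs}.

\begin{proposition}\label{prop:key}
Assume \eqref{eq:ass} and let $x\ne0$. There is a covariant function $T$ of $(\omega_e)_{e\in E(\Lambda_x)}$ with $|T|=1$ and
\[
|\E T|\ge c\,|x|^{-\frac v{2\pi}-\frac1{L_0}} .
\]
\end{proposition}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Combine Proposition~\ref{prop:key} with Lemma~\ref{lem:gauge} and \eqref{eq:param}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equality follows from Lemma~\ref{lem:gauge} by taking real parts, and the upper bound follows from Lemma~\ref{lem:upper}. For the XY weight, Laplace's method gives $v=\beta^{-1}+O(\beta^{-2})$. For the Villain weight, $\omega_e$ is a Gaussian variable of variance $\beta^{-1}$ reduced modulo $2\pi$, so $v\le\beta^{-1}$. In both cases \eqref{eq:ass} holds for large $\beta$ with $\delta=e^{-c\beta}$. Now apply Theorem~\ref{thm:general} and Jensen's inequality, and set $s(\beta)=(\beta v-1)_++2\pi\beta\delta^{1/103}$.
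\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:bkt} and~\ref{cor:sync}]
All terms of $\chi_N$ are nonnegative by Lemma~\ref{lem:gauge}. So Corollary~\ref{cor:bkt} follows from Lemma~\ref{lem:upper} and from \eqref{eq:main} applied for $|x|\le N/6$.

For Corollary~\ref{cor:sync}, the law of $\theta^*|_\Lambda$ given $(Y_e)_{e\in E(\Lambda)}$ is \eqref{eq:model} with phases $Y$. Lemma~\ref{lem:upper} then gives the upper bound. The function of Proposition~\ref{prop:key} satisfies $T(Y)e^{-i(\theta^*_x-\theta^*_0)}=T(\omega)$, which gives the lower bound.
\end{proof}

\subsection{Renormalisation group coordinates}

Let $F_0(z)\in(-\pi,\pi]$ be the representative of $\curl\omega(z)$ modulo $2\pi$. This field is gauge invariant. Define the integer field $m_0$ by
\[
F_0=\curl\omega-2\pi m_0 .
\]
Both $F_0$ and $m_0$ are odd and $\frac12$-local. For each $n\ge1$, Section~\ref{sec:map} constructs three integer-valued, odd, $L_n$-local fields:
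\begin{itemize}
\item a \emph{correction} $c_n$ on plaquettes, which is a function of $F_0$ alone;
\item a \emph{dipole field} $D_n$ on edges;
\item a field $m_n$ of \emph{unpaired charges} on plaquettes.
\end{itemize}
They satisfy
\begin{equation}\label{eq:step}
m_{n-1}-c_n=m_n+\curl D_n .
\end{equation}
The gauge-invariant field $F_n=F_0+2\pi(c_1+\dots+c_n)$ is our guess for $\curl\omega$ at scale $n$. By \eqref{eq:step},
\begin{equation}\label{eq:Fn}
F_n=\curl\Big(\omega-2\pi\sum_{k=1}^nD_k\Big)-2\pi m_n .
\end{equation}
The fields $m_n$ and $D_n$ are not gauge invariant. They are used only in the analysis. Section~\ref{sec:stab} shows that both are very sparse.

\section{Renormalisation group map}\label{sec:map}

Suppose that the coordinates have been constructed up to scale $n$. In this section and the next we abbreviate
\[
\ell=L_n,\qquad L=L_{n+1}=\ell^{3/2},\qquad \rho=\ell^{5/4},\qquad R=L/100 .
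\]

\subsection{Measuring the charge}

For a plaquette $y$, let
\[
f_y(z)=\min\Big\{1,\Big(\frac{\log(R/|z-y|_\infty)}{\log(R/\rho)}\Big)_+\Big\},\qquad f_y(y)=1 .
\]
This function equals $1$ within distance $\rho$ of $y$, and vanishes at distance $R$ or more. Since $\log(R/\rho)\ge\frac15\log\ell$,
\begin{equation}\label{eq:f}
|f_y(z)-f_y(z')|\le\frac{5|z-z'|_\infty}{\rho\log\ell},\qquad \|\np f_y\|_2^2\le\frac C{\log\ell}.
\end{equation}
The measured charge at $y$ is $\tau(y)=-\frac1{2\pi}(F_n,f_y)$. By \eqref{eq:Fn},
\begin{equation}\label{eq:tau}
\tau(y)=(m_n,f_y)-\nu(y),\qquad \nu(y)=\frac1{2\pi}(\omega,\np f_y)-\sum_{k=1}^n(D_k,\np f_y).
\end{equation}

\begin{definition}\label{def:c}
A plaquette $y$ is \emph{selected} if it is the lexicographically first maximiser of $|\tau|$ on $B(y,2R)$. Let $[t]$ be the integer nearest to $t$, with ties rounded towards zero. Set
\[
c_{n+1}(y)=\begin{cases}[\tau(y)]&\text{if $y$ is selected and }|[\tau(y)]|\le Q_n,\\0&\text{otherwise.}\end{cases}
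\]
\end{definition}

Distinct selected plaquettes are more than $2R$ apart. Otherwise they would have the same value of $|\tau|$, and each would precede the other. The field $c_{n+1}$ is odd, $4R$-local and a function of $F_0$.

\subsection{Extracting the dipoles}

Put $\mu=m_n-c_{n+1}$.

\begin{definition}\label{def:res}
A nonempty set $\cC\subset\supp\mu$ is \emph{resolved} if it has diameter at most $2R$, lies at distance more than $2R$ from $\supp\mu\setminus\cC$, and satisfies
\[
\sum_{y\in\cC}\mu(y)=0,\qquad \sum_{y\in\cC}|\mu(y)|\le2Q_n .
\]
\end{definition}

A resolved set equals $\supp\mu\cap B(y,2R)$ for each of its points $y$. So distinct resolved sets are disjoint and more than $2R$ apart.

Let $y_*$ be the lexicographically first point of a resolved set $\cC$. Join $y_*$ to each $y\in\cC$ by the dual path that runs first horizontally and then vertically. This path defines an integer function $\pi_y$ on edges with $\curl\pi_y=1_{\{y\}}-1_{\{y_*\}}$ and $\|\pi_y\|_1\le4R$. Then $D_\cC=\sum_{y\in\cC}\mu(y)\pi_y$ satisfies $\curl D_\cC=\mu1_\cC$. We define
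\[
D_{n+1}=\sum_{\cC\text{ resolved}}D_\cC,\qquad m_{n+1}=\mu-\sum_{\cC\text{ resolved}}\mu1_\cC .
\]
These fields are odd and satisfy \eqref{eq:step}. Their values at a point are determined by $\mu$ within distance $4R$, so they are $8R$-local, and hence $L$-local.

By the separation of selected plaquettes and of resolved sets, every square $b$ of side at most $2L$ satisfies
\begin{equation}\label{eq:det}
\sum_{y\in b}|c_{n+1}(y)|\le CQ_n,\qquad \sum_{e\in b}|D_{n+1}(e)|\le CQ_nL\le L^{1.01}.
\end{equation}

\subsection{Irrelevance of an isolated error}

For a plaquette $z$, let $G(z)$ be the event that the following three conditions hold:
\begin{enumerate}
\item[(G1)] $\supp m_n\cap B(z,2L)$ is empty or has diameter at most $2\ell$;
\item[(G2)] $\sum_{y\in B(z,2L)}|m_n(y)|\le Q_n$;
\item[(G3)] $|\nu(y)|\le\frac1{10}$ for all $y\in B(z,2L)$.
\end{enumerate}

\begin{lemma}\label{lem:iso}
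On $G(z)$ we have $m_{n+1}=0$ on $B(z,L)$. If in addition $m_n=0$ on $B(z,2L)$, then $\mu=0$ on $B(z,L)$.
\end{lemma}

\begin{proof}
Let $m'$ be the restriction of $m_n$ to $B(z,2L)$, and let $B'=B(z,2L-R)$. For $y\in B'$ we have $(m_n,f_y)=(m',f_y)$. If $m'=0$, then $|\tau|\le\frac1{10}$ on $B'$. So $c_{n+1}$ and $\mu$ vanish there, and both assertions hold.

Otherwise, fix $z_0\in\supp m'$ and let $\kappa=\sum_ym'(y)$. By (G1), (G2) and \eqref{eq:f},
\[
|(m',f_y)-\kappa f_y(z_0)|\le 10\,Q_n\ell/\rho\le\tfrac1{10}.
\]
Together with \eqref{eq:tau} and (G3), this gives
\begin{equation}\label{eq:approx}
|\tau(y)-\kappa f_y(z_0)|\le\tfrac15\qquad(y\in B').
\end{equation}
Hence $c_{n+1}$ and $\mu$ vanish on $B'\setminus B(z_0,R)$. If $B(z_0,R)$ does not meet $B(z,L)$, there is nothing more to prove. So we may assume that $B(z_0,10R)\subset B'$.

If $\kappa=0$, then $c_{n+1}=0$ on $B'$ by \eqref{eq:approx}. Suppose that $\kappa\ne0$. Since $0\le f_y\le1$ and $f_{z_0}(z_0)=1$, the maximum of $|\tau|$ on $B'$ is within $\frac15$ of $|\kappa|$. It is attained only in $B(z_0,R)$, and only at points where $\tau$ has the sign of $\kappa$. Let $y_0$ be the first maximiser. For every $y\in B(z_0,R)$ we have
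\[
B(z_0,R)\subset B(y,2R)\subset B',
\]
so $y$ is selected if and only if $y=y_0$. Also $[\tau(y_0)]=\kappa$ and $|\kappa|\le Q_n$. Thus $c_{n+1}=\kappa1_{\{y_0\}}$ on $B'$.

In both cases, the restriction of $\mu$ to $B'$ is supported in $B(z_0,R)$, has total charge zero, and has $\ell^1$ norm at most $2Q_n$. Its support is therefore empty or resolved, and $m_{n+1}=0$ on $B'$.
\end{proof}

\section{Stability of the bulk flow}\label{sec:stab}

Let $N_n(z)=\sum_{y\in B(z,L_n)}|m_n(y)|$.

\begin{proposition}\label{prop:bulk}
Assume \eqref{eq:ass}. For every $n\ge0$ and every plaquette $z$,
\begin{equation}\label{eq:N}
\P(N_n(z)\ne0)\le L_n^{-100},\qquad \E\,e^{N_n(z)/A_n}\le2 .
\end{equation}
For every $n\ge1$, every edge $e$ and every finitely supported real function $g$ on edges,
\begin{gather}
\P(D_n(e)\ne0)\le L_n^{-60},\qquad \E(D_n,g)^2\le L_n^{-40}\|g\|_2^2,\label{eq:D1}\\
\E\,e^{(D_n,g)}\le\exp\big(L_n^{-40}\|g\|_2^2\big)\qquad\text{if }\|g\|_\infty\le L_n^{-9/8}.\label{eq:D2}
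\end{gather}
\end{proposition}

The proof is by induction on $n$ and occupies the rest of the section.

\subsection{Initial scale}

We have $|m_0|\le2$, and $m_0(y)\ne0$ only if some edge of $y$ has $|\omega_e|\ge\pi/4$. Let $K$ count such edges among the at most $CL_0^2$ edges of the plaquettes in $B(z,L_0)$. Then $N_0(z)\le4K$. Since $\delta=L_0^{-103}$,
\[
\P(K\ne0)\le CL_0^2\delta\le L_0^{-100},\qquad \E e^{4K}\le(1+e^4\delta)^{CL_0^2}\le2 .
\]
This proves the proposition for $n=0$. We now assume it up to scale $n$.

\subsection{Probability of the good event}

\begin{lemma}\label{lem:good}
Let $M=\sum_{y\in B(z,2L)}|m_n(y)|$. Then $\E e^{M/(50A_n)}\le2$ and $\P(G(z)^c)\le L^{-100}$.
\end{lemma}

\begin{proof}
Note that $L^{-100}=\ell^{-150}$ and that $B(z,2L)$ contains at most $25\ell^3$ plaquettes.

If (G1) fails, then $m_n$ is nonzero at two plaquettes of $B(z,2L)$ that are more than $2\ell$ apart. The values of $m_n$ at two such plaquettes are independent. By \eqref{eq:N}, this event has probability at most $625\,\ell^6\ell^{-200}$.

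For (G2), cover $B(z,2L)$ by at most $C\ell$ boxes $B(z_i,\ell)$ with $z_i\in z+\lfloor\ell\rfloor\Z^2$. Then $M\le\sum_iN_n(z_i)$. The field $N_n$ is $2\ell$-local, so these variables split into $25$ classes of independent variables. By \eqref{eq:N} and the Cauchy--Schwarz inequality,
\[
\E e^{N_n(z_i)/(2A_n)}\le1+2\ell^{-50}.
\]
H\"older's inequality over the classes now gives $\E e^{M/(50A_n)}\le(1+2\ell^{-50})^{C\ell}\le2$. Hence (G2) fails with probability at most $2\exp(-\ell^{1/400}/50)$.

For (G3), fix $y$ and put $g=\np f_y$ and $t=4000\log\ell$. By \eqref{eq:f},
\[
\|tg\|_\infty\le C\ell^{-5/4},\qquad \|tg\|_2^2\le C\log\ell .
\]
The $\omega_e$ are independent and symmetric, and $\cosh u\le1+u^2$ for $|u|\le1$. So, if $v_0$ is small enough,
\[
\E e^{\pm t(\omega,g)/2\pi}\le e^{v\|tg\|_2^2}\le\ell .
\]
For $1\le k\le n$ we have $\|2^ktg\|_\infty\le C2^kL_k^{-5/4}\le L_k^{-9/8}$. Thus \eqref{eq:D2} gives
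\[
\E e^{\pm2^kt(D_k,g)}\le\exp\big(C4^kL_k^{-40}\log\ell\big)\le\ell .
\]
By Markov's inequality, each of the events
\[
\tfrac1{2\pi}|(\omega,g)|>\tfrac1{20},\qquad |(D_k,g)|>\tfrac1{20}2^{-k}\quad(1\le k\le n)
\]
has probability at most $2\ell e^{-t/20}=2\ell^{-199}$. If none of them occurs, then $|\nu(y)|\le\frac1{10}$. So (G3) fails with probability at most $50(n+1)\ell^{-196}$.

The three failure probabilities sum to at most $\ell^{-150}$.
\end{proof}

\subsection{Bound on the unpaired charges}

Lemmas~\ref{lem:iso} and~\ref{lem:good} give $\P(N_{n+1}(z)\ne0)\le L^{-100}$. Also $|m_{n+1}|\le|m_n|+|c_{n+1}|$ pointwise, so $N_{n+1}(z)\le M+CQ_n$ by \eqref{eq:det}. We have $Q_n/A_{n+1}=\ell^{-1/400}$ and $A_n/A_{n+1}=\ell^{-1/200}$. Jensen's inequality and Lemma~\ref{lem:good} then give
\[
\E e^{N_{n+1}(z)/A_{n+1}}\le e^{C\ell^{-1/400}}\,2^{50\ell^{-1/200}}\le2 .
\]
This is \eqref{eq:N} at scale $n+1$.

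\subsection{Bound on the dipoles}

If $D_{n+1}(e)\ne0$, then $\mu$ does not vanish on $B(e^+,L)$. By Lemma~\ref{lem:iso}, either $G(e^+)$ fails or $m_n$ is nonzero somewhere in $B(e^+,2L)$. Hence
\[
\P(D_{n+1}(e)\ne0)\le L^{-100}+25L^2\ell^{-100}\le L^{-60}.
\]
Partition the edges into squares $b$ of side $\lceil L\rceil$, and let $X_b=(D_{n+1},g1_b)$. These variables are symmetric because $D_{n+1}$ is odd. They split into $16$ classes of independent variables because $D_{n+1}$ is $L$-local. By \eqref{eq:det} and the Cauchy--Schwarz inequality,
\[
|X_b|\le L^{1.01}\|g\|_\infty,\qquad \E X_b^2\le\|g1_b\|_2^2\cdot CL^2\cdot L^{2.02}\cdot L^{-60}\le L^{-55}\|g1_b\|_2^2 .
\]
Therefore $\E(D_{n+1},g)^2\le16\sum_b\E X_b^2\le L^{-40}\|g\|_2^2$. If $\|g\|_\infty\le L^{-9/8}$, then $16|X_b|\le1$, and H\"older's inequality gives
\[
\E e^{(D_{n+1},g)}\le\prod_b\big(\E\cosh(16X_b)\big)^{1/16}\le\exp\Big(16\sum_b\E X_b^2\Big)\le\exp\big(L^{-40}\|g\|_2^2\big).
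\]
This proves \eqref{eq:D1} and \eqref{eq:D2} at scale $n+1$, and completes the proof of Proposition~\ref{prop:bulk}. \qed

\section{Renormalisation group computation of the two-point function}\label{sec:obs}

\subsection{Stopping the flow near the observable}

Let $\gamma,h,j$ be as in Lemma~\ref{lem:flow}. Put $\zeta_0=1$ and $\zeta_n(z)=1_{\{d(z)\ge10L_n\}}$ for $n\ge1$, and define
\begin{equation}\label{eq:T}
\hat F=F_0+2\pi\sum_{n\ge1}\zeta_nc_n,\qquad T=\exp\big(i(\omega,\gamma)+i(\hat F,h)\big).
\end{equation}
The sum has finitely many nonzero terms at each plaquette. The field $\hat F$ is gauge invariant and $\gamma$ is an integer unit flow from $0$ to $x$, so $T$ is covariant. The value $\hat F(z)$ depends only on the edges within distance $\max\{\frac12,d(z)/10\}$ of $z$. Hence $T$ depends only on the edges of $\Lambda_x$.

We have $\hat F=\curl\omega-2\pi q$ with $q=m_0-\sum_{n\ge1}\zeta_nc_n$. Summation by parts in $n$, using \eqref{eq:step}, gives
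\[
q=\sum_{n\ge0}(\zeta_n-\zeta_{n+1})\,m_n+\sum_{n\ge1}\zeta_n\curl D_n .
\]
Consequently $T=e^{i(\omega,j)}e^{-2\pi i(q,h)}$, where
\begin{equation}\label{eq:qh}
(q,h)=\sum_{n\ge0}\sum_z(\zeta_n-\zeta_{n+1})(z)\,h(z)\,m_n(z)+\sum_{n\ge1}\sum_e\np(\zeta_nh)(e)\,D_n(e).
\end{equation}

\subsection{Decomposition over scales}

Define the shells
\[
S_0=\{d<2\},\qquad S_k=\{2^k\le d<2^{k+1}\}\quad(k\ge1).
\]
Only the shells with $k\le K:=\lfloor\log_2|x|\rfloor+2$ meet the supports of $j$, $h$ and $\np(\zeta_nh)$. Let $\Xi_k$ be the sum of the terms of \eqref{eq:qh} for which $z$ or $e$ lies in $S_k$. Then
\begin{equation}\label{eq:prod}
T=\prod_{k=0}^KU_kV_k,\qquad U_k=e^{i(\omega,j1_{S_k})},\qquad V_k=e^{-2\pi i\Xi_k}.
\end{equation}
The $\sigma$-fields $\cF_k=\sigma(\omega_e:e\in S_k)$ are independent, and $U_k$ is $\cF_k$-measurable. By \eqref{eq:flow},
\begin{equation}\label{eq:shell}
\|j1_{S_k}\|_2^2\le C .
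\end{equation}

\begin{lemma}\label{lem:V}
The variable $V_k$ is $\cF_{k-1}\vee\cF_k\vee\cF_{k+1}$-measurable, where $\cF_{-1}$ is trivial, and $\E|V_k-1|^3\le L_0^{-36}$.
\end{lemma}

\begin{proof}
Consider a term of \eqref{eq:qh} with nonzero coefficient, located at a point $w$. If its index is $n\ge1$, then $d(w)\ge9L_n$. So in every case the term depends only on the edges within distance $\max\{\frac12,d(w)/9\}$ of $w$. For $w\in S_k$, these edges lie in $S_{k-1}\cup S_k\cup S_{k+1}$. This proves the first assertion.

Let $I_n$ be the set of edges with $\zeta_n(e^+)=\zeta_n(e^-)=1$, and let $J_n$ be the set of edges with $\zeta_n(e^+)\ne\zeta_n(e^-)$. Let $\mathcal B$ be the event that, for some $n$, either $m_n$ is nonzero somewhere on $\supp(\zeta_n-\zeta_{n+1})$, or $D_n$ is nonzero somewhere on $J_n$. These sets have at most $CL_{n+1}^2=CL_n^3$ and $CL_n^2$ elements respectively. By Proposition~\ref{prop:bulk},
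\[
\P(\mathcal B)\le C\sum_{n\ge0}\big(L_n^{-97}+L_n^{-58}\big)\le L_0^{-50}.
\]
On $I_n$ we have $\np(\zeta_nh)=j-\gamma$, and both $\gamma$ and $D_n$ are integer-valued. So outside $\mathcal B$,
\[
\Xi_k\equiv\sum_{n\ge1}\big(D_n,\,j1_{S_k\cap I_n}\big)\pmod 1 .
\]
By \eqref{eq:D1} and \eqref{eq:shell}, the right-hand side has $L^2(\P)$ norm at most $C\sum_{n\ge1}L_n^{-20}\le CL_0^{-20}$. Hence $\E|V_k-1|^2\le CL_0^{-40}$. The claim follows because $|V_k-1|\le2$.
\end{proof}

\subsection{Computation of the free energy}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Take $T$ from \eqref{eq:T}. By symmetry of the disorder,
\[
\E e^{ij(e)\omega_e}=\E\cos(j(e)\omega_e)\ge1-\tfrac v2j(e)^2 .
\]
If $v_0$ is small enough, then \eqref{eq:shell} gives $\E U_k\ge\frac12$. Moreover $1-u\ge e^{-u-u^2}$ for $0\le u\le\frac12$, and $\sum_ej(e)^4\le C$ by \eqref{eq:flow}. Therefore
\[
\prod_{k=0}^K\E U_k\ge\exp\Big(-\frac v2\|j\|_2^2-C\Big)\ge c\,|x|^{-v/2\pi}.
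\]
By Lemma~\ref{lem:V}, we may apply Lemma~\ref{lem:prod} to \eqref{eq:prod} with $\varepsilon=L_0^{-12}$. Since $K+1\le\log_2|x|+3$, this gives
\[
|\E T|\ge\big(1-2^{11}L_0^{-12}\big)^{K+1}\prod_{k=0}^K\E U_k\ge c\,|x|^{-\frac v{2\pi}-\frac1{L_0}}. \qedhere
\]
\end{proof}

\appendix
\section{Products of weakly dependent factors}

The following lemma is a one-dimensional polymer expansion. The induction is in the style of Dobrushin \cite{Dob}.

\begin{lemma}\label{lem:prod}
Let $(\cF_k)_{k\in\Z}$ be independent $\sigma$-fields. For $0\le k\le K$, let $U_k$ and $V_k$ be random variables of modulus one. Suppose that $U_k$ is $\cF_k$-measurable with $|\E U_k|\ge\frac12$. Suppose also that $V_k$ is $\cF_{k-1}\vee\cF_k\vee\cF_{k+1}$-measurable with $\E|V_k-1|^3\le\varepsilon^3$, where $\varepsilon\le2^{-12}$. Then
\[
\Big|\E\prod_{k=0}^KU_kV_k\Big|\ge(1-2^{11}\varepsilon)^{K+1}\prod_{k=0}^K|\E U_k| .
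\]
\end{lemma}

\begin{proof}
Let $I=\{0,\dots,K\}$, $u_k=\E U_k$ and $W_k=V_k-1$. For $S\subset I$ put
\[
\varphi(S)=\E\Big[\prod_{i\in I}\frac{U_i}{u_i}\prod_{i\in S}V_i\Big],
\]
so that $\varphi(\emptyset)=1$. It suffices to prove, by induction on $|S|$, that
\begin{equation}\label{eq:ind}
|\varphi(S\cup\{k\})-\varphi(S)|\le2^{11}\varepsilon\,|\varphi(S)|\qquad(k\in I\setminus S).
\end{equation}

Call two indices adjacent if they differ by at most $2$, and let $\Gamma^{(r)}$ be the $r$-neighbourhood of $\Gamma$ in $I$. In $\varphi(S\cup\{k\})-\varphi(S)$, expand $W_k\prod_{i\in S}(1+W_i)$. Group the terms according to the connected component $\Gamma$ of $k$ in the set of indices that carry a factor $W_i$. The other such indices form an arbitrary subset of $S\setminus\Gamma^{(2)}$. By independence,
\[
\varphi(S\cup\{k\})-\varphi(S)=\sum_{\substack{k\in\Gamma\subset S\cup\{k\}\\ \Gamma\text{ connected}}}w(\Gamma)\,\varphi\big(S\setminus\Gamma^{(2)}\big),\qquad
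w(\Gamma)=\E\Big[\prod_{i\in\Gamma}W_i\prod_{i\in\Gamma^{(1)}}\frac{U_i}{u_i}\Big].
\]
The $W_i$ with indices in one residue class modulo $3$ are independent. H\"older's inequality therefore gives $|w(\Gamma)|\le(8\varepsilon)^{|\Gamma|}$.

By the induction hypothesis, adding one index to a proper subset of $S$ reduces $|\varphi|$ by a factor of at most $2$. Hence $|\varphi(S\setminus\Gamma^{(2)})|\le2^{5|\Gamma|}|\varphi(S)|$. There are at most $r2^{r-1}\le4^r$ connected sets of size $r$ containing $k$. So the left-hand side of \eqref{eq:ind} is at most
\[
\sum_{r\ge1}(2^{10}\varepsilon)^r|\varphi(S)|\le2^{11}\varepsilon\,|\varphi(S)|. \qedhere
\]
\end{proof}

\end{document}
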